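\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\bRic}{\overline{\mathrm{Ric}}}
\newcommand{\bRm}{\overline{\mathrm{Rm}}}
\newcommand{\bR}{\overline{R}}
\newcommand{\bg}{\overline{g}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}

\title{Uniqueness of Ricci flow through the FIK singularity}
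\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that four dimensional Ricci flow has exactly one continuation through a singularity modelled on the FIK shrinker, among all complete flows whose scalar curvature is at least $-c/t$ for some $c<1$. Nothing is assumed about the topology of the continuation, and it is not assumed to be symmetric, to be K\"ahler, or to have curvature $O(1/t)$. This proves a stronger form of a conjecture of Kim and Ozuch. As an application, the surgery in Hughes' flow to Taub-NUT is replaced by a canonical continuation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Ricci flow on a manifold $M$ is a family of Riemannian metrics satisfying
\[
\partial_t g(t)=-2\Ric(g(t)).
\]
Such a flow often becomes singular in finite time. It can sometimes be restarted by surgery, but surgery involves choices, and one would like to know that the equation itself determines what happens next. Bamler and Kleiner \cite{BK} proved that it does in dimension three. Angenent and Knopf \cite{AK} showed that it need not from dimension five onwards.

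In dimension four, a sphere of self-intersection $\pm1$ can shrink to a point. The model for this is FIK, the shrinking soliton on $\mathbb{CP}^2\setminus\{\mathrm{pt}\}$ found by Feldman, Ilmanen and Knopf \cite{FIK}. At its singular time FIK becomes the cone $\cC=(0,\infty)\times S^3$ with metric
\[
g_{\cC}=dr^2+\frac{r^2}{\sqrt2}(\sigma_1^2+\sigma_2^2)+\frac{r^2}{2}\sigma_3^2 ,
\]
where the $\sigma_i$ are left invariant $1$-forms, orthonormal for the unit round metric. One way to leave this cone is along an expanding K\"ahler soliton on $\mathbb{R}^4$ due to Cao \cite{Cao}. Whether the flow through the singularity is unique was asked in \cite[Question 4]{FIK}.

This singularity appears in the simulations of perturbed Taub-Bolt metrics by Holzegel, Schmelzer and Warnick \cite{HSW}. Motivated by these, Hughes \cite{Hug} constructed a flow which forms an FIK singularity and, after a surgery made by hand, converges to Taub-NUT. Kim and Ozuch \cite{KO} then showed that FIK singularities form from open sets of initial metrics on closed manifolds, that the singular time slice has an isolated point modelled on $\cC$, and that the gluing of Gianniotis and Schulze \cite{GS} continues the flow. They conjecture \cite[Conjecture 1.6]{KO} that this continuation does not depend on the gluing, and is the only one with $\Rm\geq -o(1/t)$ near the singular point. Here and below the singular time is $t=0$. This paper proves uniqueness in a much larger class.

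\begin{definition}\label{def}
A connected Riemannian four-manifold $(Z,g_Z)$ \emph{has FIK singularities} if the following hold.
\begin{enumerate}[i)]
\item Its metric completion adds finitely many points. Each has a punctured neighbourhood identified with $\{r<r_0\}\subset\cC$ so that $r^k|\nabla^k(g_Z-g_\cC)|\to0$ as $r\to0$, for all $k$. We put $r=r_0$ on the rest of $Z$.
\item On each set $\{r\geq\delta\}$, all derivatives of the curvature are bounded and the injectivity radius is bounded below.
\end{enumerate}
A Ricci flow $(X,g(t))$, $0<t<T$, \emph{comes out of $Z$} if it is connected and complete, has bounded curvature on compact time intervals, and
\begin{enumerate}[i)]
\item[iii)] $Z$ is an open subset of $X$ and $g(t)\to g_Z$ in $C^\infty_{loc}(Z)$ as $t\to0$,
\item[iv)] for small $\delta$, the set $X(\delta):=X\setminus\{r>\delta\}$ is a compact domain with boundary $\{r=\delta\}$.
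\end{enumerate}
\end{definition}

Condition iv) is automatic when $X$ is closed. No condition is placed on the topology, diameter or volume of $X\setminus Z$. The slices of \cite[Theorem B]{KO} are of this kind: pseudolocality and Shi's estimates give scale invariant bounds for all derivatives of their curvature, so the conical chart can be smoothed to give i) for every $k$.

\begin{theorem}\label{main}
Let $Z$ have FIK singularities. There is a Ricci flow $(X,g(t))$ coming out of $Z$, with scalar curvature bounded below, such that
\begin{enumerate}[i)]
\item If $(X',g'(t))$ comes out of $Z$ and has scalar curvature
\begin{equation}\label{scal}
R\geq -\frac{c}{t}\qquad\text{for some }c<1\text{ and all small }t,
\end{equation}
then there is a diffeomorphism $\psi:X'\to X$, equal to the identity on $Z$, with $\psi^*g(t)=g'(t)$ for as long as both flows exist.
\item $X(\delta)$ consists of one ball for each singular point. For small $t$ we have $|\Rm|\leq C/t$, and near each singular point $t^{-1}g(t)$ converges smoothly to Cao's expander as $t\to0$.
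\end{enumerate}
\end{theorem}

Every complete four dimensional Ricci flow has $R\geq-2/t$, so \eqref{scal} only asks for a better constant in a universal inequality. We do not know if it can be dropped. It holds if $\Rm\geq-o(1/t)$, and it holds for the flows of \cite{GS}, because their blow ups are Cao's expander. Hence Theorem \ref{main} proves the conjecture of Kim and Ozuch. One may take $Z=\cC$, so the theorem also says that Cao's soliton is the only expander asymptotic to $\cC$ with $R\geq0$, on any manifold.

The earlier uniqueness results that we know of restrict the geometry of the competing flow. Expanders with nonnegative curvature operator are determined by their cone \cite{Der}, and flows out of cones with weakly PIC1 curvature are expanders \cite{CLP}. Flower, Lee and Schulze \cite{FLS} prove uniqueness from singular initial data for flows with nonnegative sectional curvature and scale invariant curvature bounds. Chen, Hallgren and Lavoyer \cite{CHL} prove uniqueness among K\"ahler flows with $R\leq C/t$. In the other direction, Deruelle, Ozuch and Schulze \cite{DOS} show that uniqueness fails for the cone of any unstable expander. So the main difficulty is to rule out flows which are far from Cao's soliton, possibly on a different manifold.

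The proof also shows that the details of a surgery do not matter in the limit. A \emph{smoothing} of $Z$ is a sequence of complete manifolds $(X_i,g_i)$ of bounded curvature, where $X_i$ is obtained from $\{r\geq r_i\}$, $r_i\to0$, by attaching a compact orientable manifold to each boundary sphere. We require that $g_i\to g_Z$ uniformly with all derivatives on each set $\{r\geq\delta\}$, that $\limsup_i\Vol\,X_i(\delta)\to0$ as $\delta\to0$, and that
\begin{equation}\label{sob}
R\geq-C,\qquad \|\xi\|_{L^4}^2\leq C\big(\|\nabla\xi\|^2_{L^2}+\|\xi\|_{L^2}^2\big)\quad\text{for all }\xi,
\end{equation}
with $C$ independent of $i$.

\begin{theorem}\label{surgery}
Suppose that the Ricci flows of a smoothing of $Z$ exist on a common time interval. Then $X_i$ is diffeomorphic to $X$ for large $i$, and for small $t>0$ the flows converge to $g(t)$ in the pointed Cheeger-Gromov sense.
\end{theorem}

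\begin{corollary}\label{nut}
Let $G(t)$ be the pre-surgery flow of \cite[Theorem 1.1]{Hug}. Its singular time slice has a single FIK singularity, and exactly one maximal flow satisfying \eqref{scal} comes out of it. This flow lives on $\mathbb{R}^4$, is $U(2)$-symmetric and immortal, and converges to the Taub-NUT metric with the same mass as $G$.
\end{corollary}

The idea of the proof is to compare volumes. The harmonic map heat flow between two Ricci flows preserves $1$-Lipschitz maps when the target is nonnegatively curved, a principle which goes back to Lee and Tam \cite{LT}. So any flow out of $\cC$ has a $1$-Lipschitz map of degree one to Cao's expander, and has at least as much volume. If the cone were flat and $R\geq0$, the excess volume would be non-increasing, hence zero. For $\cC$ we have to compare the two scalar curvatures, in the spirit of Llarull \cite{Lla}. We do this with a relative version of Perelman's $\lambda$-functional \cite{Per}, normalised at infinity as in \cite{Has}. The new ingredient is that a combination of this functional with the excess volume is monotone, with no assumption that the two flows are close. This rests on an explicit inequality for the curvature of Cao's soliton.

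\medskip
Outline of the paper:

\smallskip
Section \ref{S2} computes the curvature of Cao's expander and records the known estimates that will be used.

\smallskip
Section \ref{S3} defines the monotone quantity and deduces that the excess volume is small at most scales.

\smallskip
Section \ref{S4} proves Theorem \ref{rigid}, which says that a smooth flow starting near $\cC$, with an arbitrary noncollapsed cap of small volume and almost nonnegative scalar curvature, is close to Cao's expander at time one.

\smallskip
Section \ref{S5} shows that blow ups of a flow satisfying \eqref{scal} meet the hypotheses of Theorem \ref{rigid}.

\smallskip
Section \ref{S6} proves Theorems \ref{main} and \ref{surgery} and Corollary \ref{nut}.

\section{Cao's expander and some known estimates}\label{S2}

Throughout, $\Box=\partial_t-\Delta$, and $\nabla_t$ is Uhlenbeck's time derivative, for which the evolving metric is parallel. Symmetric $2$-tensors are identified with endomorphisms, and $S\cdot T=\tr(ST)$. We write $\Rm(S)_{ab}=R_{acdb}S^{cd}$, with the sign for which $\Rm(g)=\Ric$.

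\subsection{The expander}
For $z\geq0$ and a function $F$ on $[0,1]$, put $\av{F}=\int_0^1F(u)e^{-uz}du$. Let
\[
\gamma=\frac{\sqrt2-1}{2}=0.2071\ldots,\qquad \alpha=2\gamma\av{u},\qquad\beta=2\gamma\av{1-u}.
\]
Cao's expander is the manifold $E=\mathbb{C}^2$, with complex structure $I$ and the K\"ahler metric
\[
\bg=\frac{dz^2}{z(1+2\beta)}+2\sqrt2\,z(\sigma_1^2+\sigma_2^2)+2z(1+2\beta)\sigma_3^2 .
\]
Barred quantities will refer to this metric. Let $V=\nabla z$ and $\nu=V/|V|$. Let $\Pi_1$ be the projection onto the span of $\nu$ and $I\nu$, and $\Pi_2$ the complementary projection. Write $v\odot w=v\otimes w+w\otimes v$.

\begin{lemma}\label{cao}
The sectional curvatures of the plane $\Pi_1$, of the mixed planes, and of the plane $\Pi_2$ are
\[
k_1=-\alpha'=2\gamma\av{u^2},\qquad k_{12}=-\tfrac12\beta'=\gamma\av{u(1-u)},\qquad k_2=2\gamma\av{(1-u)^2}.
\]
The curvature operator is nonnegative, $0<\alpha\leq\beta\leq\gamma$, and
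\begin{gather}
\bRic=\alpha\Pi_1+\beta\Pi_2=\nabla^2z-\tfrac12\bg,\qquad \bR=2\alpha+2\beta=4\gamma\av{1},\qquad |V|^2=z(1+2\beta),\notag\\
\nabla\bR=-2\alpha V,\qquad \nabla^2\bR=-\alpha(\bg+2\bRic)+2k_1V\otimes V,\label{hessR}\\
\nabla_W\bRic=-\bg(W,V)(k_1\Pi_1+2k_{12}\Pi_2)-k_{12}(\Pi_2W\odot V+I\Pi_2W\odot IV).\label{dRic}
\end{gather}
\end{lemma}

\begin{proof}
Write $\bg=ds^2+b^2(\sigma_1^2+\sigma_2^2)+c^2\sigma_3^2$. Then $b_s=c/b$, which is the K\"ahler condition, and so $k_1=-c_{ss}/c$, $k_{12}=-b_{ss}/b$ and $k_2=4(b^2-c^2)/b^4$. Integration by parts gives $(z\beta)'=\alpha$ and $\gamma-\beta=\gamma z\av{(1-u)^2}$. The formulas for the sectional curvatures and for $\nabla^2z$ follow. The Ricci eigenvalues are $k_1+2k_{12}=\alpha$ and $k_2+2k_{12}=\beta$, and $\beta-\alpha=2zk_{12}$. The curvature operator is nonnegative because $k_{12}\geq0$ and, by Cauchy-Schwarz, $k_1k_2\geq4k_{12}^2$. Equation \eqref{hessR} is the chain rule. For \eqref{dRic}, use $\nabla_W\Pi_1=\frac1{2z}(\Pi_2W\odot V+I\Pi_2W\odot IV)$.
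\end{proof}

Let $\bg(t)$ be $t$ times the pullback of $\bg$ by the flow of $-V/t$, so that $\bg(1)=\bg$. This is a Ricci flow, and as $t\to0$ it converges on $E\setminus\{0\}$ to $g_\cC$. We use this to identify $E\setminus\{0\}$ with $\cC$. Since $\bRic\geq0$, we have $\bg(t)\leq g_\cC$. At $t=1$ we have $\nabla_t\bRic=-\bRic-\nabla_V\bRic$, and comparing eigenvalues gives
\begin{equation}\label{harnack}
2\nabla_t\bRic-\nabla^2\bR=-\bRic+2\bRic^2+2\bRm(V\otimes V),
\end{equation}
where $\bRm(V\otimes V)=|V|^2(k_1I\nu\otimes I\nu+k_{12}\Pi_2)$.

\subsection{Pseudolocality and entropy}\label{known}
The following results hold for complete four dimensional Ricci flows with bounded curvature.

By \emph{pseudolocality} we mean the theorem of Perelman and Lu \cite{Per,Lu} combined with Shi's local estimates. Suppose that an initial ball of radius $\rho$ has volume at least $\rho^4/C$ and satisfies $|\nabla^k\Rm|\leq C_k\rho^{-2-k}$. Then bounds of the same form hold on the concentric ball of radius $\rho/2$ for $0\leq t\leq\rho^2/A^2$. The number $A$ depends only on $C$ and $C_0$.

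Let $K$ be the conjugate heat kernel based at $(x,t)$, evaluated at time $t-\theta$. The pointed Nash entropy is
\[
\cN_{x,t}(\theta)=-\int K\log K-2\log(4\pi\theta)-2 .
\]
We use the following results of Bamler \cite{Bam1}, valid when $\theta R\geq-1$. See \cite{Bam2,MZ} for the non-compact case, and \cite{HN} for an earlier form of (E3).
\begin{enumerate}
\item[(E1)] $\cN_{x,t}(\theta)$ is non-increasing in $\theta$. Also $\int(|\nabla K|^2/K+RK)\leq2/\theta$, and there is a point $y$ with $\int d^2(y,\cdot)K\leq C\theta$.
\item[(E2)] $K\leq C\theta^{-2}e^{-\cN_{x,t}(\theta)}$. If $|\Rm|\leq1/\theta$ on $B_t(x,\sqrt\theta)$, then this ball has volume at least $C^{-1}e^{\cN_{x,t}(\theta)}\theta^2$.
\item[(E3)] There is $\epsilon>0$ such that $\cN_{x,t}(\theta)\geq-\epsilon$ implies $|\Rm|(x,t)\leq\epsilon^{-2}\theta^{-1}$.
\end{enumerate}

\subsection{The harmonic map heat flow}
Let $\phi_t:(X,g(t))\to(E,\bg(t))$ be a map. In an orthonormal frame of $X$, write $\phi_i$ for its differential, $\phi_{ij}$ for its Hessian and $\tau=\phi_{ii}$ for its tension field. Repeated indices are summed, and tensors on $E$ are evaluated at $\phi$. Put
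\[
P=\phi_i\otimes\phi_i,\qquad D=1-P .
\]
The map is $1$-Lipschitz exactly when $D\geq0$. Commuting derivatives gives
\begin{equation}\label{comm}
\Ric_{ij}\phi_j=\phi_{ijj}-\nabla_i\tau+\bRm(P)\phi_i .
\end{equation}
So if $g(t)$ is a Ricci flow and $\partial_t\phi=\tau$, then $(\nabla_t-\Delta)\phi_i=-\bRm(D)\phi_i$, and
\begin{equation}\label{Devol}
(\nabla_t-\Delta)D=2\phi_{ij}\otimes\phi_{ij}+\bRm(D)P+P\,\bRm(D).
\end{equation}

\begin{lemma}[cf.\ \cite{LT}]\label{lip}
Let $(X,g(t))$, $t\in[s,1]$, $s>0$, be a complete Ricci flow with bounded curvature. Let $\phi_s:(X,g(s))\to(E,\bg(s))$ be smooth, $1$-Lipschitz, and constant outside a compact set. Then the harmonic map heat flow starting at $\phi_s$ exists on $[s,1]$ and is $1$-Lipschitz.
\end{lemma}

\begin{proof}
The flow exists for as long as $|d\phi|$ is bounded; see \cite{CZ,HT} and \cite[Appendix A]{BK}. Let $\ell$ be the largest eigenvalue of $P$. Since $D\geq1-\ell$ and $\bg$ has nonnegative sectional curvature, $\bRm(D)\geq(1-\ell)\bRic$. So \eqref{Devol} gives $\Box\ell\leq C\ell(\ell-1)$ in the barrier sense where $\ell\geq1$. The maximum principle gives $\ell\leq1$.
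\end{proof}

If diffeomorphisms $\phi_t$ evolve by the harmonic map heat flow from a Ricci flow $g'$ to a Ricci flow $g$, then $h=\phi_*g'-g$ solves the Ricci-DeTurck equation
\begin{equation}\label{deturck}
(\nabla_t-\Delta)h=2\Rm(h)+\dv(h*\nabla h)+\nabla h*\nabla h+\Rm*h*h .
\end{equation}
As long as $|h|$ is small, $\phi_t$ continues to exist as a diffeomorphism, $|\tau|\leq C|\nabla h|$, and $h$ satisfies the usual maximum principle and interior derivative estimates \cite{CZ}, \cite[Appendix A]{BK}.

\begin{lemma}\label{L2}
Suppose that $g(t)$ satisfies $t|\Rm|\leq C$, $tR\geq-0.05$, and $t\,\Rm(S)\cdot S\leq0.22|S|^2$ for all symmetric $S$. There is $\epsilon_0(C)>0$ such that if $h$ solves \eqref{deturck} with $|h|\leq\epsilon_0$ on the support of a time independent weight $w$, then
\[
\frac{d}{dt}\int|h|^2w^2\leq\frac1t\int|h|^2w^2+C'\int|h|^2|\nabla w|^2 .
\]
The flow $\bg(t)$ satisfies the hypotheses, with $\gamma$ in place of $0.22$.
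\end{lemma}

\begin{proof}
Multiply \eqref{deturck} by $2hw^2$ and integrate by parts. The term $-2|\nabla h|^2w^2$ absorbs the other terms containing $\nabla h$, up to $C'|h|^2|\nabla w|^2$. What remains is at most $(0.88+0.05+C'\epsilon_0)t^{-1}|h|^2w^2$. For $\bg(t)$, let $S$ have eigenvalues $S_i$, and let $k(i,j)\geq0$ be the sectional curvatures in its eigenbasis. Then
\[
\bRm(S)\cdot S=\sum_{i\neq j}k(i,j)S_iS_j\leq\sum_i\bRic_{ii}S_i^2\leq\frac{\gamma}{t}|S|^2.\qedhere
\]
\end{proof}

\section{A monotone quantity}\label{S3}

This section compares an arbitrary Ricci flow with $\bg(t)$ by means of a $1$-Lipschitz map. To avoid difficulties at infinity, the flow is cut off and joined to $\bg(t)$ at a large radius $B$.

\begin{definition}
Let $X$ be a connected oriented manifold which, outside a compact domain, is identified with $\{r>A/\sqrt B\}\subset E$. Write $X(\rho)=X\setminus\{r>\rho\}$. Metrics $g(t)$ and maps $\phi_t:X\to E$, for $t\in[1/B,1]$, form a \emph{comparison pair} if
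\begin{enumerate}
\item[(C1)] on $X(B)$, $g$ is a Ricci flow with $tR\geq-10^{-4}$, $\partial_t\phi=\tau$, and $D\geq0$,
\item[(C2)] $g=\bg$ and $\phi=\mathrm{id}$ on $\{r\geq2B\}$,
\item[(C3)] on $\{r\geq A\sqrt t\}$, for $k\leq10$ and $j\leq1$,
\[
r^{k+2j}|\partial_t^j\nabla^k(g-\bg)|+r^{k+2j-1}|\partial_t^j\nabla^k(\phi-\mathrm{id})|\leq C(t/r^2)^{20},
\]
\item[(C4)] $\Vol_{g(t)}X(A\sqrt t)\leq Ct^2$.
\end{enumerate}
\end{definition}

Here $\phi-\mathrm{id}$ is defined using the exponential map of $g_\cC$, and $A$ is large. Let $J=\det d\phi$ be the signed Jacobian. As $\phi$ has degree one, $\int(1-J)$ is the excess volume of $X$ over $E$. The main result of this section is the following.

\begin{proposition}\label{mono}
There is $C'$, depending only on $A$ and $C$, such that every comparison pair with $B\geq C'$ satisfies
\[
\int_{1/B}^1\frac{1}{t^3}\int_X|1-J|\,dV_{g(t)}\,dt\leq C'.
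\]
\end{proposition}

For a vector field $W$ on $E$, define $W^\phi$ on $X$ by $\iota_{W^\phi}dV_g=\phi^*(\iota_WdV_{\bg})$. Then $\dv W^\phi=J\dv W$. If $D\geq0$, then for the projection $\Pi$ onto any $2$-plane,
\begin{equation}\label{alg}
|W^\phi|\leq|W|,\qquad |d\phi^TW-W^\phi|\leq(1-J)|W|,\qquad \Pi\cdot D\leq2(1-J).
\end{equation}
Indeed, in suitable oriented frames $d\phi$ is diagonal with entries $\lambda_i\in[-1,1]$, and $W\mapsto W^\phi$ is diagonal with entries $\mu_i=\prod_{j\neq i}\lambda_j$. We have $|\mu_i|\leq1$ and $|\lambda_i-\mu_i|\leq1-\lambda_i\mu_i$. The two eigenvalues of $P$ compressed to $\Pi$ have product at least $J^2$, so their sum is at least $2|J|$.

\subsection{The functional}
Put
\[
U=1+t\bR,\qquad \cR=R-\bR+2\bRic\cdot D,\qquad \cV(t)=\int_XU(1-J).
\]
Note that $U\leq1+4\gamma<1.829$, that $\cR$ has compact support, and that $t\cR>-1$. Let $\Theta(K)=L(K-1.83)_+^4$, with $L$ chosen so that $\Theta'(1.85)=1$. Define
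\[
\mu(t)=\inf_y\int_X\Big(4|\nabla y|^2+\cR y^2+\frac1t\Theta(y^2)\Big),\qquad \Lambda(t)=\frac{\cV(t)}{t^2}-\frac{\mu(t)}{t},
\]
where the infimum is over $y$ with $y-1\in L^4$ and $\nabla y\in L^2$. The quantity $\Lambda$ is scale invariant.

The function $K\mapsto t\cR K+\Theta(K)$ is increasing for $K\geq1.85$. So we may restrict to $0\leq y^2\leq1.85$, and a minimiser $y\geq0$ exists. By the strong maximum principle and elliptic regularity, it is positive and $C^4$. Near infinity it is harmonic, so $\nabla^k(y-1)=O(r^{-2-k})$. Writing $K=y^2=e^{-f}$, we have
\begin{equation}\label{EL}
0<K\leq1.85,\qquad \cR+2\Delta f-|\nabla f|^2+t^{-1}\Theta'(K)=0 .
\end{equation}

\subsection{Its derivative}
In this subsection we scale so that $t=1$, and compute time derivatives using $\partial_tg=-2\Ric$ and $\partial_t\phi=\tau$. The failure of these equations on $\{B\leq r\leq2B\}$ is dealt with in \ref{endmono}. All integrations by parts are justified by (C2) and the decay of $f$. Put
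\[
\tau_f=\tau-d\phi(\nabla f),\qquad N_a=(2\nabla_a\bRic_{bc}-4\nabla_c\bRic_{ab})D^{bc}.
\]

\begin{lemma}\label{Fder}
If $\partial_tK=-\Delta K+RK$, then
\begin{multline*}
\frac{d}{dt}\int(\cR+|\nabla f|^2)K\geq\int K\Big[4\bRic(\tau_f,\tau_f)+(2\nabla\bR+N)\cdot\tau_f\\
-\bRic\cdot D+2\bRm(V\otimes V)\cdot D+2\tr(\bRic\,D\,\bRic\,P)\Big].
\end{multline*}
\end{lemma}

\begin{proof}
Write $T=\bRic$, $\Ric_f=\Ric+\nabla^2f$ and $\Delta_f=\Delta-\nabla_{\nabla f}$. We have $\Box(\bR\circ\phi)=2|T|^2+D\cdot\nabla^2\bR$. So by Perelman's formula the left side equals
\[
\int K\Big[2|\Ric_f|^2-2|T|^2-D\cdot\nabla^2\bR+2\Box(T\cdot D)\Big].
\]
We use $2|\Ric_f|^2\geq4\Ric_f\cdot\phi^*T-2\tr(TPTP)$. By \eqref{comm},
\[
(\Ric_f)_{ij}\phi_j=\Delta_f\phi_i-\nabla_i\tau_f+\bRm(P)\phi_i .
\]
Pair this with $T\phi_i$ and integrate by parts against $K$. Writing $\nabla_jT$ for the derivative of $T\circ\phi$, we get
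\begin{multline*}
\int K\,\Ric_f\cdot\phi^*T=\int K\Big[-T(\phi_{ij},\phi_{ij})+\tfrac12\nabla_jT\cdot\nabla_jD\\
+T(\tau_f,\tau_f)+P^{bc}\nabla_cT_{ab}\tau_f^a+\tr(TP\,\bRm(P))\Big].
\end{multline*}
By \eqref{Devol},
\[
\Box(T\cdot D)=(\nabla_tT-P^{ab}\nabla_a\nabla_bT)\cdot D+2T(\phi_{ij},\phi_{ij})+2\tr(TP\,\bRm(D))-2\nabla_jT\cdot\nabla_jD .
\]
Add four times the first formula to twice the integral of the second. The terms $T(\phi_{ij},\phi_{ij})$ cancel, and the curvature terms add up to $4\tr(TPT)$. Moreover
\[
-2\int K\,\nabla_jT\cdot\nabla_jD=2\int K\,(P^{ab}\nabla_a\nabla_bT+\nabla_{\tau_f}T)\cdot D,
\]
so the second derivatives of $T$ cancel too. The sum is therefore
\[
\int K\Big[4T(\tau_f,\tau_f)+4P^{bc}\nabla_cT_{ab}\tau_f^a+2\nabla_{\tau_f}T\cdot D+2\nabla_tT\cdot D+4\tr(TPT)\Big].
\]
By the contracted Bianchi identity, the second and third terms equal $(2\nabla\bR+N)\cdot\tau_f$. Finally $4\tr(TPT)-2\tr(TPTP)-2|T|^2=-2\tr(TDTD)$, and \eqref{harnack} gives the result.
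\end{proof}

Now let $Y=V/(4z+16)$, and define
\begin{align*}
a&=(2+\bR)U-2\alpha|V|^2-(2K-1)\overline\Delta\,\bR,\\
M&=(2U+K)\bRic-(2K-1)\nabla^2\bR-2K\,\bRm(V\otimes V),\\
\mathcal{I}_1&=a(1-J)-M\cdot D,\\
\mathcal{I}_2&=K\big[4\bRic(\tau_f,\tau_f)+N\cdot\tau_f+2\tr(\bRic\,D\,\bRic\,P)\big],\\
\mathcal{I}_3&=U|\nabla f|^2+2\nabla f\cdot\big(d\phi^T\nabla\bR-K(\nabla\bR)^\phi-K(K-1)Y^\phi\big)+(K-1)^2J\dv Y .
\end{align*}

\begin{lemma}\label{Lder}
At any time when $\mu$ is differentiable, $-\Lambda'\geq\int(\mathcal{I}_1+\mathcal{I}_2+\mathcal{I}_3)$.
\end{lemma}

\begin{proof}
We have $-\Lambda'=2\cV-\cV'+\mu'-\mu$. The integral of $\phi^*(U\,dV_{\bg})$ over a large domain is unaffected by compactly supported changes of $\phi$. Also $\partial_tU=-V\cdot\nabla\bR=2\alpha|V|^2$. Hence
\[
\cV'=\int(2\alpha|V|^2-\bR U)(1-J)+\tau\cdot\nabla\bR-U(R-\bR),
\]
and so
\begin{equation}\label{one}
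2\cV-\cV'=\int\big[(2+\bR)U-2\alpha|V|^2\big](1-J)-2U\bRic\cdot D-\tau\cdot\nabla\bR+U\cR .
\end{equation}
Multiplying \eqref{EL} by $K-U$ and integrating gives
\begin{equation}\label{two}
\int U\cR-\mu=\int U|\nabla f|^2+2\nabla f\cdot d\phi^T\nabla\bR+(K-U)\Theta'-\Theta .
\end{equation}
Since $K$ is a minimiser, $\mu'$ can be computed using any variation of $K$ of finite energy. We take the one in Lemma \ref{Fder}, for which
\begin{equation}\label{three}
\frac{d}{dt}\int\frac{\Theta(K)}{t}=\int-\Theta+\Theta''|\nabla K|^2+R(K\Theta'-\Theta)\geq\int-\Theta-0.001\,\Theta' .
\end{equation}
The terms involving $\Theta$ in \eqref{two} and \eqref{three} add up to at least $(K-1.83)\Theta'-2\Theta=2\Theta\geq0$, and can be discarded.

The vector field $(2K-1)\big(d\phi^T\nabla\bR-(\nabla\bR)^\phi\big)$ has compact support. Integrating its divergence gives
\[
\int\nabla\bR\cdot(2K\tau_f-\tau)=\int(2K-1)\big[D\cdot\nabla^2\bR-(1-J)\overline\Delta\,\bR\big]-2K\,\nabla f\cdot(\nabla\bR)^\phi .
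\]
Integrating the divergence of $(K-1)^2Y^\phi=O(r^{-5})$ gives
\[
0=\int(K-1)^2J\dv Y-2K(K-1)\nabla f\cdot Y^\phi .
\]
Combining these two identities with \eqref{one}, \eqref{two} and Lemma \ref{Fder} completes the proof.
\end{proof}

\subsection{A pointwise inequality}
This is where the precise shape of Cao's soliton is used.

\begin{lemma}\label{point}
At any point where $D\geq0$ and $0\leq K\leq1.85$,
\[
\mathcal{I}_1\geq0.6(1-J),\qquad\mathcal{I}_2\geq-0.14(1-J),\qquad\mathcal{I}_3\geq-0.41(1-J).
\]
\end{lemma}

\begin{proof}
The inequalities $xe^{-x}\leq1/e$ and $\sqrt x\,e^{-x}\leq(2e)^{-1/2}$, with $x=uz$, give
\begin{equation}\label{moments}
z\av{u^j}\leq\frac1{je}\quad(j\geq1),\qquad z\av{u^2(1-u)}\leq\frac1{6e},\qquad z\av{u}^2\leq\frac2{9e}.
\end{equation}
In particular $\alpha|V|^2\leq2\gamma(1+2\beta)/e$ and $k_1|V|^2\leq\gamma(1+2\beta)/e$. Recall that $1+2\beta\leq\sqrt2$ and $\bR\leq4\gamma<0.8285$.

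\smallskip
\emph{The term $\mathcal{I}_1$.} It is affine in $K$, so we need only consider $K=0$ and $K=1.85$. Suppose $M\leq M'=m_1\Pi_1+m_2\Pi_2$ with $m_1,m_2\geq0$. Then \eqref{alg} gives $\mathcal{I}_1\geq(a-\tr M')(1-J)$, and
\[
a-\tr M'=2+(1-K)\bR-\bR^2+2(K-1)\alpha|V|^2-\tr(M'-M).
\]
By \eqref{hessR},
\[
M=(2U+K)\bRic+(2K-1)\alpha(\bg+2\bRic)-2(2K-1)k_1V\otimes V-2K\,\bRm(V\otimes V).
\]

If $K=0$, take $M'=M+2k_1IV\otimes IV$. This is nonnegative because $\alpha\leq\beta$ and $2\alpha\leq\bR$. Then
\[
a-\tr M'=2+\bR-\bR^2-2(\alpha+k_1)|V|^2\geq2-6\sqrt2\,\gamma/e>1.3 .
\]

If $K=1.85$ and $z\leq7/4$, take $M'=M+1.7k_1V\otimes V$. We have $k_1\leq\frac23\alpha$, as $\av{u^2}/\av{u}$ is decreasing in $z$. Also $k_{12}\leq\frac12\alpha$ and $|V|^2\leq2.48$. Hence $m_1,m_2\geq(6.55-3.7\cdot\frac23\cdot2.48)\alpha\geq0$, and
\[
a-\tr M'=2-0.85\bR-\bR^2+1.7(\alpha-k_1)|V|^2\geq2-0.85(0.8285)-(0.8285)^2>0.6 .
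\]

If $K=1.85$ and $z\geq7/4$, let $M'$ be the sum of the first two terms of $M$. The functions $\bR$ and $\beta$ are decreasing. Evaluating them at $z=7/4$ gives $\bR\leq0.392$ and $\beta\leq0.125$. So
\[
a-\tr M'=2-0.85\bR-\bR^2-(2\alpha+5.4k_1)|V|^2\geq1.51-9.4(1.25)\gamma/e>0.6 .
\]

\smallskip
\emph{The term $\mathcal{I}_2$.} Its last summand is nonnegative. Substituting \eqref{dRic} into the definition of $N$ gives
\[
N=(2k_1\Pi_1+8k_{12}\Pi_2)(D-I^{-1}DI)V .
\]
As $D\geq0$, the operator norms satisfy $\|D-I^{-1}DI\|^2\leq\|D\|^2\leq1-J^2\leq2(1-J)$. Completing the square in $\tau_f$,
\[
\mathcal{I}_2\geq-2K(1-J)\,|V|^2\max\Big\{\frac{k_1^2}{4\alpha},\frac{4k_{12}^2}{\beta}\Big\}.
\]
By Cauchy-Schwarz, $k_1^2/4\alpha\leq\frac\gamma2\av{u^3}$ and $4k_{12}^2/\beta\leq2\gamma\av{u^2(1-u)}$. So by \eqref{moments} the coefficient of $-(1-J)$ is at most $3.7\sqrt2\,\gamma/(3e)<0.14$.

\smallskip
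\emph{The term $\mathcal{I}_3$.} Since $|V|^2\leq Uz$, we have
\[
\frac{|\nabla\bR|^2}{U}\leq16\gamma^2z\av{u}^2\leq0.057,\qquad \frac{K^2|Y|^2}{U}\leq\frac{z}{4(z+4)^2}\leq0.057 .
\]
Since $\overline\Delta z=2+\bR=1+U$,
\[
\frac{1}{4(z+2)}\leq\frac{z+8}{4(z+4)^2}\leq\dv Y\leq\frac{2+\bR}{16}\leq0.177 .
\]
By \eqref{moments}, $16\gamma^2(z+2)z\av{u}^2\leq16\gamma^2(e^{-2}+\frac{4}{9e})<\frac14$. So both $|\nabla\bR|^2/U$ and $K^2|Y|^2/U$ are at most $\dv Y$. The vectors $\nabla\bR$ and $Y$ point in opposite directions, and therefore
\[
|\nabla\bR+KY|^2\leq U\min\{0.057,\dv Y\}.
\]
Now $\mathcal{I}_3=U|\nabla f|^2+2\nabla f\cdot(v-w)+(K-1)^2J\dv Y$, where
\[
v=d\phi^T\nabla\bR-(\nabla\bR)^\phi,\qquad w=(K-1)(\nabla\bR+KY)^\phi .
\]
By \eqref{alg}, $|v|\leq(1-J)|\nabla\bR|$ and $|w|^2\leq U(K-1)^2\dv Y$. Using $|K-1|\leq1$ and $1-J\leq2$,
\begin{align*}
\mathcal{I}_3&\geq-\frac{|v|^2+2|v||w|+|w|^2}{U}+(K-1)^2J\dv Y\\
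&\geq-4(0.057)(1-J)-0.177(1-J)\geq-0.41(1-J).\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Proposition \ref{mono}}\label{endmono}
Constants now depend only on $A$ and $C$. By (C3) and (C4), $|\cV|\leq C't^2$ and $\int\cR_-\leq C't$, where we use $t\cR>-1$ on $X(A\sqrt t)$. Hence $\mu\geq-C't$. Testing with a function $y$ which vanishes on $X(A\sqrt t)$ and equals one outside $X(2A\sqrt t)$ gives $\mu\leq C't$. So
\[
|\Lambda|\leq C',\qquad\int|\nabla y|^2\leq C't\quad\text{for any minimiser }y.
\]
The function $\mu$ is an infimum of functions of $t$ with a common Lipschitz constant, so it is Lipschitz.

On the annulus $\{B\leq r\leq2B\}$, the tensors $\partial_tg+2\Ric$, $\partial_t\phi-\tau$ and $D$ are $O(B^{-40})$ in $C^2$. The first two change the derivative of $\Lambda$, computed with $y$ fixed, by $O(B^{-30})$. This is because $y$ is bounded, $\int|\nabla y|^2\leq C'$, $t\geq1/B$, and the annulus has volume $O(B^4)$. The inequality $D\geq0$ may fail on the annulus. There $|D|+|1-J|=O(B^{-40})$, and the same completions of squares as in Lemma \ref{point} bound each $\mathcal{I}_j$ below by $-O(B^{-40})$. Lemmas \ref{Lder} and \ref{point} therefore give, for almost every $t$,
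\[
\Lambda'(t)\leq-\frac{1}{20t^3}\int_X|1-J|+O(B^{-30}).
\]
Integrating over $[1/B,1]$ proves the proposition.\qed

\section{Ricci flow starting close to the cone}\label{S4}

Proposition \ref{mono} gives a scale at which the excess volume is small. In this section that is improved to smooth closeness, which is then propagated forwards in time.

\begin{theorem}\label{rigid}
Let $(X_i,g_i(t))$, $t\in[0,1]$, be connected complete Ricci flows of bounded curvature such that
\begin{enumerate}[i)]
\item $X_i$ contains a copy of $\{r_i\leq r\leq1/r_i\}\subset\cC$, where $r_i\to0$, and $g_i(0)\to g_\cC$ in $C^\infty_{loc}(\cC)$.
\item Each sphere $\{r=\rho\}$ bounds a compact orientable domain $X_i(\rho)$ on its inner side, and $\limsup_i\Vol_{g_i(0)}X_i(\rho)\to0$ as $\rho\to0$.
\item $R\geq-\delta_i$ with $\delta_i\to0$, and $\cN_{x,t}(\theta)\geq-C$ for all $x$ and $0<\theta<t\leq1$.
\end{enumerate}
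Then, along a subsequence, there are $B_i\to\infty$ and embeddings $\phi_i:X_i(B_i)\to E$ such that $\phi_{i*}g_i(1)-\bg\to0$, uniformly in $C^2$ and locally smoothly. The estimate \emph{(C3)} holds for $g_i$ and $\phi_i$ at $t=1$, with constants independent of $i$.
\end{theorem}

\begin{proof}
\emph{Step 1: comparison pairs.} Choose $a_i\to0$ so slowly that $g_i(0)$ is $a_i/10$-close to $g_\cC$ on $\{a_i\leq r\leq3/a_i\}$. Let $\chi_i(r)\geq0$ be supported in this interval, with $|\chi_i'|\leq1-a_i/2$, and equal to $(1-a_i)(r-2a_i)$ on $[3a_i,1/a_i]$. We can arrange that $\chi_i$ vanishes exponentially at the ends of its support. Define a map $X_i\to E$ by $(r,\omega)\mapsto(\chi_i(r),\omega)$ on the annulus, sending everything else to the origin. It is smooth. Since $\bg(s)\leq g_\cC$, it is $1$-Lipschitz from $g_i(s_i)$ to $\bg(s_i)$ if $s_i\to0$ fast enough. By Lemma \ref{lip} it evolves to $1$-Lipschitz maps $\phi_i(t)$ for $t\in[s_i,1]$.

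By pseudolocality there is $A$ such that $|\nabla^k\Rm(g_i)|\leq C_kr^{-2-k}$ on any compact subset of $\{r\geq A\sqrt t,\ r>0\}$, once $i$ is large. On such a set, interior estimates give $|\partial_t\phi_i|\leq C(t-s_i)^{-1/2}$, so $\phi_i$ moves points by at most $C\sqrt t$. After increasing $A$, the point $\phi_i(x,t)$ stays within $r(x)/10$ of $x$. Schauder estimates then bound all derivatives of $\phi_i$ at scale $r$, up to the initial time.

So a subsequence of $(g_i,\phi_i)$ converges smoothly on $\{r\geq A\sqrt t,\ r>0\}$. The limit solves the Ricci flow and the harmonic map heat flow, has scale invariant bounds on all derivatives, and has initial value $(g_\cC,\mathrm{id})$. The pair $(\bg,\mathrm{id})$ has the same properties. The equations determine all time derivatives at $t=0$, so by Taylor's theorem the limit satisfies (C3).

Hence, if $B_i\to\infty$ slowly enough, $(g_i,\phi_i)$ satisfies (C3) for $t\in[1/B_i,1]$ and $r\leq3B_i$. By ii) and $R\geq-\delta_i$, we can also arrange (C4). Interpolating to $(\bg,\mathrm{id})$ on $\{B_i\leq r\leq2B_i\}$ gives comparison pairs, with the original flow and map on $X_i(B_i)$. We keep the same notation for them.

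The interval $[B_i^{-1},B_i^{-1/2}]$ contains more and more disjoint intervals of the form $[t,4t]$. So Proposition \ref{mono} gives $t_i\to0$ with
\begin{equation}\label{small}
\eta_i:=t_i^{-3}\int_{t_i}^{4t_i}\!\!\int|1-J|\,dV\,dt\to0 .
\end{equation}

\smallskip
\emph{Step 2: a curvature bound.} Rescale so that $t_i=1$. We claim that $|\Rm|$ is bounded on $X_i(2A)\times[2,3]$, independently of $i$. If not, there are points $(x_i,t_i')$ in this set with $Q_i=|\Rm|(x_i,t_i')\to\infty$. Choose $\kappa_i\to0$ with $\kappa_iQ_i\to\infty$ and $\eta_i/\kappa_i^3\to0$. By \eqref{small} there is $\theta_i\in[\kappa_i,2\kappa_i]$ such that $\int|1-J|=o(\theta_i^2)$ at time $t_i'-\theta_i$. We will show that
\begin{equation}\label{nash}
\liminf_i\cN_{x_i,t_i'}(\theta_i)\geq0,
\end{equation}
which contradicts (E3).

Let $K_i$ be the conjugate heat kernel of the original flow, based at $(x_i,t_i')$, at time $t_i'-\theta_i$. Let $\zeta$ be a cutoff function equal to one on $X_i(2A)$ and supported in $X_i(4A)$. By (C3), $|\Box\zeta|$ is bounded, so $\int\zeta K_i\geq1-C\theta_i$. Now rescale again so that $\theta_i=1$, and put $\xi_i=\zeta\sqrt{K_i}$. By (E1), (E2) and iii), there are points $y_i$ such that
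\[
K_i\leq C,\qquad\int\xi_i^2\to1,\qquad\int|\nabla\xi_i|^2\leq\tfrac12+o(1),\qquad\int d^2(y_i,\cdot)K_i\leq C .
\]
Also $\int|1-J|\to0$, and the rescaled targets, based at $\phi_i(y_i)$, converge to $\mathbb{R}^4$.

Since $\phi_i$ has degree one, it pushes $J\,dV$ forward to the volume measure of the target. So it pushes $dV$ forward to a measure which differs from the volume measure by $o(1)$ in total variation. By the area formula, the points with more than one preimage have measure at most $\int(|J|-J)=o(1)$. Define, almost everywhere on the target,
\[
w_i(y)=\sum_{\phi_i(x)=y}\operatorname{sign}J(x)\,\xi_i(x).
\]
Then $w_i\circ\phi_i=\xi_i$ outside a set of volume $o(1)$, and $w_i$ is the sum of a uniformly bounded function and one tending to zero in $L^1$. For a compactly supported vector field $W$, \eqref{alg} gives
\[
\Big|\int w_i\dv W\Big|=\Big|\int\nabla\xi_i\cdot W^{\phi_i}\Big|\leq\|\nabla\xi_i\|_{L^2}\big(\|W\|_{L^2}+o(1)\|W\|_{L^\infty}\big).
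\]
So the $w_i$ are locally bounded in $BV$. A subsequence converges in $L^1_{loc}(\mathbb{R}^4)$ to a bounded function $w$ with $\int|\nabla w|^2\leq\frac12$.

As $\phi_i$ is $1$-Lipschitz, the second moment bound shows that no mass is lost, so $\int w^2=1$. Since $-K_i\log K_i\geq-CK_i$, sets of small $K_i$-mass can only make a small negative contribution to the entropy. Therefore, by the Euclidean logarithmic Sobolev inequality,
\begin{align*}
\liminf_i\Big(-\int K_i\log K_i\Big)&\geq-\int w^2\log w^2\\
&\geq2\log4\pi+4-4\int|\nabla w|^2\geq2\log4\pi+2 .
\end{align*}
This is \eqref{nash}, and the claim follows.

\smallskip
\emph{Step 3: closeness at time $3t_i$.} Keep the scale $t_i=1$. By Step 2 and (C3), the curvature is uniformly bounded for $t\in[2,3]$, and by (E2) unit balls have volume bounded below. As $\phi_i$ is $1$-Lipschitz, interior estimates bound all of its derivatives for $t\in[\frac52,3]$. So \eqref{small} and (C3) imply that $J\to1$ uniformly for these times. By \eqref{alg}, $D\to0$ as well.

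Thus $\phi_i$ is a proper local diffeomorphism of degree one, and so a diffeomorphism onto $E$. The tensor $h=\phi_{i*}g_i-\bg$ tends to zero uniformly. By (C3) it also tends to zero in $L^2$.

\smallskip
\emph{Step 4: closeness at time one.} Return to the original scale, and let $[3t_i,T_i]\subset[3t_i,1]$ be the maximal interval on which $|h|\leq\epsilon_0$. On it, $h$ solves \eqref{deturck} in $\{r\leq B_i/2\}$. Apply Lemma \ref{L2} with a cutoff function $w$ which equals one on $\{r\leq B_i/4\}$ and is supported in $\{r\leq B_i/2\}$. By (C3), $\int|h|^2|\nabla w|^2\leq CB_i^{-78}t^{40}$. Therefore
\[
\int|h|^2w^2\leq o(t_i)\,t+CB_i^{-78}t^{41}=o(t^2),
\]
uniformly on $[3t_i,T_i]$. Interior estimates at scale $\sqrt t$, together with (C3), show that $h$ tends to zero uniformly on this interval. So $T_i=1$ for large $i$, and the same estimates give the convergence of the derivatives of $h$.
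\end{proof}

\section{Ricci flow out of a space with FIK singularities}\label{S5}

In this section $(X,g(t))$ is any flow which comes out of $Z$ and satisfies \eqref{scal}, where we may take $c>0$. Applying pseudolocality from times tending to zero, we find $A$ such that $g(t)$ is smooth on $Z$ up to $t=0$ and
\begin{equation}\label{ext}
|\nabla^k\Rm|\leq C_kr^{-2-k}\qquad\text{on }\{r\geq A\sqrt t\}.
\end{equation}
The cone has positive scalar curvature, and the spheres $\{r=\mathrm{const}\}$ in it are mean convex. After increasing $A$ and fixing a small $\delta$, the same is true of $g(t)$ on $\{A\sqrt t\leq r\leq\delta\}$. Below, times are small compared with $\delta^2/A^2$.

\begin{lemma}\label{core}
Each component of $X(\delta)$ is orientable and has exactly one boundary sphere. Moreover $R\geq0$ on $X(\delta)$, and $\Vol_{g(t)}X(A\sqrt t)\leq Ct^2$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a component of $X(\delta)$, or its orientation cover if it is not orientable. It has nonempty boundary since $X$ is connected. Let $\eta$ solve the heat equation on $\Omega$ from time $s$, with a fixed constant value on each boundary sphere. On the boundary $\Delta\eta=0$, so $\partial_n|\nabla\eta|^2=-2H|\nabla\eta|^2\leq0$, where $n$ is the outward normal and $H$ the mean curvature. As $\Box|\nabla\eta|^2=-2|\nabla^2\eta|^2$, we get
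\[
\frac{d}{dt}\int_\Omega|\nabla\eta|^2\leq-\int_\Omega R|\nabla\eta|^2\leq\frac ct\int_\Omega|\nabla\eta|^2 .
\]
Suppose that $\eta(s)$ is locally constant outside $\{A\sqrt s\leq r\leq2A\sqrt s\}$, with $|\nabla\eta(s)|\leq Cs^{-1/2}$. Then for fixed $t$,
\begin{equation}\label{cap}
\int_\Omega|\nabla\eta(t)|^2\leq Cs\,(t/s)^c\to0\qquad\text{as }s\to0 .
\end{equation}
If $\Omega$ had two boundary spheres, we could give them the values $0$ and $1$. Then \eqref{cap} would contradict the connectedness of $\Omega$. This proves the first statement, because the orientation cover of a non-orientable component is connected and has at least two boundary spheres.

Let $\chi$ be a cutoff function of $r/\sqrt t$, equal to one on $X(A\sqrt t)$ and supported in $X(2A\sqrt t)$. Let $\eta_s$ solve the heat equation on $X(\delta)$ with zero boundary values and $\eta_s(s)=\chi(s)$. By \eqref{cap}, $\eta_s(t_0)\to0$ in $L^2$ as $s\to0$, for each fixed $t_0$.

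Let $K$ solve the conjugate heat equation on $X(\delta)$ with zero boundary values and $0\leq K(t_0)\leq1$. Then $0\leq K\leq(t_0/t)^c$, and
\[
\int\chi K\Big|_{t=s}=\int\eta_sK\Big|_{t=t_0}\to0\qquad\text{as }s\to0 .
\]
The function $\Box\chi$ is $O(1/t)$ and is supported in annuli of volume $O(t^2)$. So $\frac{d}{dt}\int\chi K=\int K\Box\chi\leq Ct(t_0/t)^c$, and hence
\begin{equation}\label{mass}
\int\chi K\Big|_{t=s}\leq Ct_0^c\,s^{2-c}\qquad\text{for all }s\leq t_0 .
\end{equation}
Taking $s=t_0$ and $K(t_0)=\chi(t_0)$ gives the volume bound.

Finally, $\Box R\geq0$, $R>0$ on $\partial X(\delta)$, and $R(s)\geq-(c/s)\chi(s)$ on $X(\delta)$. So $R\geq-(c/s)\eta_s$ by the maximum principle. By \eqref{mass}, $\int RK\geq-Cs^{1-c}$ at time $t_0$. Letting $s\to0$ gives $R(t_0)\geq0$, since $K(t_0)$ was arbitrary.
\end{proof}

With \eqref{ext}, this shows that $R\geq-C$ on $X$, and that $\Vol_{g(t)}X(\rho)\leq C\rho^4$ for $A\sqrt t\leq\rho\leq\delta$.

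\begin{lemma}\label{entropy}
We have $\cN_{x,t}(\theta)\geq-C$ for all $x$ and all small $0<\theta<t$. The same holds, uniformly in $i$, for the Ricci flows of a smoothing of $Z$.
\end{lemma}

\begin{proof}
Let $K$ be the conjugate heat kernel based at $(x,t)$, evaluated at time $s<t/2$. By (E1), $\int|\nabla\sqrt K|^2\leq C/t$. Since $R\geq-C$, the maximum principle shows that $\sup K$ stays bounded as $s\to0$.

The space $Z$ is bi-Lipschitz to a complete manifold of bounded geometry with finitely many points removed. So the Sobolev inequality in \eqref{sob} holds on $\{r\geq\rho\}$ with a constant independent of $\rho$, for the metric $g(s)$ with $s\leq\rho^2/A^2$. Applying it to $\sqrt K$,
\[
\int K^2\leq\frac{C}{t^2}+C\rho^4\sup K^2 .
\]
Let $s\to0$ and then $\rho\to0$. Jensen's inequality $-\int K\log K\geq-\log\int K^2$ gives $\liminf_{s\to0}\cN_{x,t}(t-s)\geq-C$, and (E1) gives the result. For a smoothing, apply \eqref{sob} directly at $s=0$.
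\end{proof}

\begin{proposition}\label{structure}
The flow $(X,g(t))$ satisfies ii) of Theorem \ref{main}. For small $t$ it satisfies the hypotheses of Lemma \ref{L2}, and balls of radius $\sqrt t$ have volume at least $t^2/C$.
\end{proposition}

\begin{proof}
Take any $t_i\to0$, and put $\lambda_i=t_i-s_i$, where $s_i/t_i\to0$ fast. By \eqref{ext} and Lemmas \ref{core} and \ref{entropy}, the flows $\lambda_i^{-1}g(s_i+\lambda_it)$ satisfy the hypotheses of Theorem \ref{rigid} at each singular point. As the sequence was arbitrary, $t^{-1}g(t)$ converges to $\bg$ on the components of $X(\rho\sqrt t)$, for each fixed $\rho$. In particular these components are balls. Outside $X(\rho\sqrt t)$ we have $t|\Rm|\leq C\max\{\rho^{-2},t\}$ by \eqref{ext}. The curvature statements follow because $\gamma<0.22$, and the volume bound follows from (E2).
\end{proof}

\section{Proof of the main results}\label{S6}

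\subsection{Uniqueness}
Let $(X,g(t))$ and $(X',g'(t))$ both come out of $Z$ and satisfy \eqref{scal}. By \cite{CZ} it is enough to identify them on a short interval $(0,T_0]$.

On $Z$ the two flows have the same value and the same first time derivative at $t=0$. So \eqref{ext} gives
\begin{equation}\label{taylor}
|g(t)-g'(t)|\leq C(t/r^2)^2\qquad\text{on }\{r\geq A\sqrt t\}.
\end{equation}
As in Proposition \ref{structure}, apply Theorem \ref{rigid} to both flows along a common sequence $t_j\to0$. This gives embeddings $\phi_j$ and $\phi_j'$ into $E$ near each singular point. Define $\psi_j:X'\to X$ to be $\phi_j^{-1}\circ\phi_j'$ on $X'(\rho_j\sqrt{t_j})$ and the identity on $\{r\geq2\rho_j\sqrt{t_j}\}$, and interpolate in between. Here $\rho_j\to\infty$ slowly. By (C3) and \eqref{taylor}, $\psi_j$ is a diffeomorphism, and at time $t_j$ the tensor $h_j=\psi_{j*}g'-g$ satisfies
\[
\sup|h_j|\to0,\qquad\int_{X(\delta)}|h_j|^2=o(t_j^2),\qquad|h_j|\leq Ct_j^2\ \text{ outside }X(\delta).
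\]
Evolve $\psi_j$ by the harmonic map heat flow from time $t_j$, for as long as $|h_j|\leq\epsilon_0$ and $t\leq T_0$.

Let $d$ be the pseudo-distance on $X$ obtained from $g_Z$ by collapsing each component of $X(\delta)$ to a point. For $x\in X$ put $w_x=e^{-md(x,\cdot)}$. By the bounded geometry of $Z$, we can fix $m$ so that $\int w_x^2\leq C$ for all $x$. Also $|\nabla w_x|\leq Cw_x$ for $t\leq T_0$. Lemma \ref{L2} gives, uniformly in $x$ and $t$,
\[
\int|h_j|^2w_x^2\leq C\,\frac{t}{t_j}\,o(t_j^2)=o(t^2).
\]
For $t\leq2t_j$, the maximum principle shows that $\sup|h_j|\to0$. For $t\geq2t_j$, we have $|\nabla h_j|\leq C/\sqrt t$. Together with the last estimate and the volume bound of Proposition \ref{structure}, this again gives $\sup|h_j|\to0$. So for large $j$ the maps $\psi_j(t)$ exist up to time $T_0$, and $h_j\to0$ uniformly on $X\times[t_j,T_0]$.

Interior estimates now give
\[
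|\partial_t\psi_j|\leq C|\nabla h_j|\leq o(1)(t-t_j)^{-1/2},
\]
so the distance moved by $\psi_j$ tends to zero. A subsequence of the $\psi_j(t)$ therefore converges to a map $\psi$ which does not depend on $t$, is the identity on $Z$, and is an isometry from $g'(t)$ to $g(t)$. This proves that any two such flows agree.

\subsection{Existence}\label{exist}
We use the gluing of \cite{GS}, with Theorem \ref{rigid} in place of the stability estimates used there. For small $s$, let $g_s$ equal $\bg(s)$ on $\{r\leq s^{1/4}\}\subset E$ at each singular point, equal $g_Z$ on $\{r\geq2s^{1/4}\}$, and interpolate in between. On the gluing region both metrics are close to $g_\cC$ at scale $r$, so the scalar curvature there is positive. The $g_s$ are uniformly bi-Lipschitz to one complete metric of bounded geometry. Hence they form a smoothing of $Z$ as $s\to0$. They also satisfy $|\nabla^k\Rm|\leq C_k(r+\sqrt s)^{-2-k}$.

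Let $C_0=\sup|\Rm(\bg)|$. We claim that there is $T_0>0$ such that, for all small $s$, the flow $g_s(t)$ exists on $[0,T_0]$ and satisfies $t|\Rm|\leq2C_0$. If not, there are $s_i\to0$ and first times $T_i\to0$ at which $\sup t|\Rm|=2C_0$. The initial curvature bound gives $T_i\geq s_i/C$.

If $T_i/s_i$ is bounded, then the flows rescaled by $s_i^{-1}$ subconverge near each singular point to $\bg(1+t)$, by Hamilton's compactness theorem and \cite{CZ}. If $T_i/s_i\to\infty$, then the flows rescaled by $T_i^{-1}$ satisfy the hypotheses of Theorem \ref{rigid}, by Lemma \ref{entropy}. In both cases, at time $T_i$ we have $T_i|\Rm|\leq C_0+o(1)$ on $\{r\leq\rho\sqrt{T_i}\}$, for every fixed $\rho$. For $\rho$ large, pseudolocality gives $T_i|\Rm|\leq C_0$ elsewhere. This contradiction proves the claim.

By (E2) and Hamilton's compactness theorem, the flows subconverge as $s\to0$ to a complete flow $(X,g(t))$ on $(0,T_0]$ with $R\geq-C$. By pseudolocality they also converge smoothly on compact subsets of $Z\times[0,T_0]$, which embeds $Z$ in $X$ and gives iii) of Definition \ref{def}. At a fixed small positive time, the domains bounded by $\{r=\delta\}$ have bounded volume and curvature and are noncollapsed. So their components have bounded diameter, and $X(\delta)$ is compact. Thus $(X,g(t))$ comes out of $Z$. Together with the previous subsection and Proposition \ref{structure}, this proves Theorem \ref{main}.\qed

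\subsection{Proof of Theorem \ref{surgery}}
We claim that there is $T_0>0$ such that, on each compact subinterval of $(0,T_0]$, the flows $g_i(t)$ satisfy $t|\Rm|\leq2C_0$ for large $i$. If not, there are times $T_j\to0$ at which this bound fails for $g_{i_j}$, where $i_j$ can be taken as large as we wish compared with $1/T_j$. By Lemma \ref{entropy}, the flows $T_j^{-1}g_{i_j}(T_jt)$ then satisfy the hypotheses of Theorem \ref{rigid}, and we reach a contradiction as in \ref{exist}.

As in \ref{exist}, every subsequence now has a further subsequence converging to a flow which comes out of $Z$ and has $R\geq-C$. By Theorem \ref{main} this flow is $(X,g(t))$. The compact domains $X_i(\delta)$ converge smoothly to $X(\delta)$, so $X_i$ is diffeomorphic to $X$ for large $i$.\qed

\subsection{Proof of Corollary \ref{nut}}
Write $U(2)$-symmetric metrics as $ds^2+b^2(\sigma_1^2+\sigma_2^2)+c^2\sigma_3^2$. Such a complete metric is in the class $G_{AF}$ if
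\begin{equation}\label{GAF}
c\leq b,\qquad b_s\geq0,\qquad c_s\geq0,
\end{equation}
and $|\Rm|=O(s^{-2-\epsilon})$ for some $\epsilon>0$. Its mass is $\lim_{s\to\infty}1/c$. Di Giovanni \cite{DG} proved that Ricci flow on $\mathbb{R}^4$ preserves this class, and that flows of positive mass are immortal and converge to the Taub-NUT metric of that mass. From \cite{Hug} we use that $G(t)$ lies in $G_{AF}$ with positive mass, that its blow ups at the bolt converge to FIK, and that $c^2|\Rm|\leq C$ up to the singular time.

Since FIK is asymptotic to $\cC$, pseudolocality gives, at every small scale $\lambda$, an invariant annulus on which $G(t)$ stays smooth up to the singular time and ends close to $\{\lambda\leq r\leq2\lambda\}\subset\cC$. Outside this annulus we have $c\geq\lambda/C$, because $c_s\geq0$. So the curvature is bounded there. Let $Z$ be the union of these outer regions, with the limit metric. In the arc length coordinate it has a single FIK singularity, and it satisfies \eqref{GAF}. Theorem \ref{main} gives a unique continuation $g(t)$, on $\mathbb{R}^4$.

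Far from the bolt, the curvature is bounded up to and beyond the singular time, so $\Box|\Rm|\leq C|\Rm|$ there. The barrier $Ce^{Ct}s^{-2-\epsilon}$, with $s$ the initial arc length, shows that the curvature decay persists. The mass is then unchanged, as $|\partial_t\log c|\leq|\Ric|$.

The metrics $g_s$ of \ref{exist} are $U(2)$-symmetric. They satisfy \eqref{GAF}, because $\bg$ and $g_Z$ do, and the inequalities are strict on the cone. So their flows lie in $G_{AF}$, and the symmetry and \eqref{GAF} pass to the limit. Hence $g(t)\in G_{AF}$ for $t>0$, and Di Giovanni's theorem completes the proof.\qed

\end{document}
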